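\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Definition}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma_c}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\par\nobreak\smallskip}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2\par\nobreak\smallskip}

\title[Self similar blow up in the intercritical range]{Self similar blow up dynamics for NLS equations in the whole intercritical range}
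\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The focusing equation $i\partial_tu+\Delta u+u|u|^{p-1}=0$ on $\R^N$ is shown to have infinitely many radial self similar blow up profiles whenever its scaling exponent satisfies $0<\s<\sqrt N$. This covers every $L^2$ supercritical and $H^1$ subcritical power in every dimension, the energy critical power, and every $L^2$ supercritical power if $N\leq 4$. Each profile describes the singularity of a finite energy solution. For $\s<1$, a theorem of Z.~Li then shows that this dynamics is asymptotically stable in $H^1$ up to a finite codimension. The proof uses no smallness of $\s$ and no numerical input.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the formation of singularities for
\begin{equation}\label{nls}
i\partial_tu+\Delta u+u|u|^{p-1}=0,\qquad (t,x)\in[0,T)\times\R^N,
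\end{equation}
with $N\geq1$ and $p>1$. Set
\[
\alpha=\frac2{p-1},\qquad \s=\frac N2-\alpha .
\]
The rescaling $\lambda^\alpha u(\lambda^2t,\lambda x)$ preserves both the equation and the $\dot H^{\s}$ norm. The values $\s=0$ and $\s=1$ are critical for the conserved mass and energy, and the range $0<\s<1$ is called intercritical. There the Cauchy problem is locally well posed in $H^1$, see \cite{GV}, and large solutions may blow up.

Since the work of Zakharov, blow up for $\s>0$ has been expected to occur through self similar solutions
\begin{equation}\label{defS}
S(t,x)=\frac{e^{i\gamma(t)}}{\lambda^\alpha(t)}Q_b\Big(\frac x{\lambda(t)}\Big),\quad \lambda(t)=\sqrt{2b(T-t)},\quad \gamma(t)=-\frac{\log(T-t)}{2b},
\end{equation}
see \cite{SS}. Here $b>0$, and the profile has to solve
\begin{equation}\label{profile}
\Delta Q_b-Q_b+ib(\alpha Q_b+y\cdot\nabla Q_b)+Q_b|Q_b|^{p-1}=0 .
\end{equation}
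A general radial solution of \eqref{profile} is the sum, at infinity, of a tail $|y|^{-\alpha-i/b}$ and of a tail which oscillates like $e^{-ib|y|^2/2}$. The relevant profiles are those for which the second tail is absent. This is one complex condition on the two real unknowns $b$ and $|Q_b(0)|$.

\subsection{The slightly supercritical case}

For $N\leq5$ and $0<\s\ll1$, Merle, Rapha\"el and Szeftel \cite{MRS} found an open subset of $H^1$ on which blow up takes place at the self similar speed. They perturb the $L^2$ critical log-log analysis and use only approximate profiles. Exact profiles for $0<\s\ll1$ were constructed in all dimensions by Bahri, Martel and Rapha\"el \cite{BMR}, after the works \cite{KL}, \cite{RK}. Li \cite{Li2}, \cite{Li3} proved that the profiles of \cite{BMR} are asymptotically stable for $N\leq10$, using, as in \cite{MRS}, a coercivity property which is checked numerically.

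\subsection{On the whole intercritical range}

When $\s$ is not small, the known results rely on computer assistance. Donninger and Sch\"orkhuber \cite{DS} obtained a profile for $N=p=3$, and Donninger and Lichtnecker \cite{DL} continued it to powers close to $3$. Dahne and Figueras \cite{DF} obtained two profiles for $N=p=3$ and eight for $N=1$, $p=5.6$.

The existence of one nonvanishing profile for each $N\geq 1$ and each intercritical $p$ is stated as a conjecture in \cite{Li1}. The computations of Budd, Chen and Russell \cite{BCR} suggest that there is in fact an infinite sequence of profiles, and this is the first part of \cite[Conjecture (NLS)]{DF}. The following result shows what such a profile implies for the flow.

\begin{Thm}[Finite codimensional stability, {\cite[Theorem 1.5 (i)]{Li1}}]\label{thmli}
Let $N\geq1$, $0<\s<1$ and $b>0$. Let $Q_b$ be a smooth radial solution of \eqref{profile} which does not vanish. Assume that, as $r\to+\infty$, $r^\alpha|Q_b(r)|$ has a positive limit and $\partial_r^jQ_b=O(r^{-\alpha-j})$ for all $j\geq1$. Then there is a Lipschitz manifold of finite codimension in $H^1$ of initial data for which the solution of \eqref{nls} blows up at $T=\frac1{2b}$ and has the form
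\begin{equation}\label{decomp}
u(t,x)=\frac{e^{i\gamma(t)}}{\lambda^\alpha(t)}\,[Q_b+\e(t)]\Big(\frac x{\lambda(t)}\Big),
\end{equation}
with $\lambda,\gamma$ as in \eqref{defS} and $|\e(t)|_{\dot H^\sigma\cap\dot H^1}\lesssim(T-t)^{\frac{\sigma-\s}2}$, where $0<\sigma-\s\ll1$.
\end{Thm}

\subsection{Statement of the results}

We prove the existence of the conjectured profiles under the sole assumption
\begin{equation}\label{range}
0<\s<\sqrt N .
\end{equation}

\begin{Thm}[Infinitely many self similar profiles]\label{thmprofile}
Let $N\geq1$ and $p>1$ satisfy \eqref{range}. There is a strictly decreasing sequence $b_n\to0$ with $\sum_nb_n=+\infty$ such that, for each $b=b_n$, \eqref{profile} has a smooth radial solution $Q_b$ with the following properties.

\noindent(i) Shape: $Q_b$ does not vanish, $Q_b(0)=1+O(b^2)$, and $\partial_r|Q_b|<0$ for $r>0$.

\noindent(ii) Self similar tail: there is $c_b\in\C\setminus\{0\}$ such that, as $r\to+\infty$ with $b$ fixed,
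\begin{equation}\label{tail}
Q_b(r)=c_b\,r^{-\alpha-\frac ib}\big(1+O(r^{-2})\big),\qquad \partial_r^jQ_b(r)=O(r^{-\alpha-j})\quad\forall j\geq1 .
\end{equation}
\end{Thm}

These profiles are not in $L^2$, but they govern solutions of finite mass and energy. Fix a smooth radial function $\chi$ with $\chi=1$ for $|x|\leq1$ and $\chi=0$ for $|x|\geq2$.

\begin{Thm}[Self similar blow up with finite energy]\label{thmblowup}
Assume \eqref{range}, let $Q_b$ be one of the profiles of Theorem \ref{thmprofile}, and let $m>\frac N2$ be an integer.

\noindent(i) There are $T>0$ and a radial solution $u\in\mathcal C([0,T),H^m)$ of \eqref{nls} such that $u(t)-\chi S(t)$ converges in $H^m$ as $t\to T$, with $S$ given by \eqref{defS}. In particular $\lambda^\alpha(t)|u(t)|_{L^\infty}\to |Q_b(0)|$. Moreover,
\[
\forall\sigma\in[0,\s),\quad u(t)\to u^*\ \text{ in }H^\sigma\ \text{ as }t\to T,
\]
where $u^*(x)=c^*|x|^{-\alpha-i/b}$ for $|x|\leq1$ and $c^*\neq0$.

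\noindent(ii) If $\s<1$, this solution has the form \eqref{decomp} with $|\nabla\e(t)|_{L^2}\lesssim\lambda^{1-\s}(t)$, and the conclusion of Theorem \ref{thmli} holds for $Q_b$.
\end{Thm}

\noindent{\it Comments on Theorems \ref{thmprofile} and \ref{thmblowup}}

\medskip
{\it 1. Range of exponents}: Condition \eqref{range} contains the whole intercritical range. Hence Theorem \ref{thmprofile} proves the conjecture of \cite{Li1}, and the existence of the infinite family conjectured in \cite{DF}. It also contains the energy critical power for all $N\geq3$. Since $\s<\frac N2$, it contains every $p>1+\frac4N$ when $N\leq4$. To our knowledge, no infinite family was known for any fixed $(N,p)$, and no smooth self similar blow up was known for the focusing equation with $\s\geq1$.

\medskip
{\it 2. On stability}: We remove both restrictions $N\leq5$ and $\s\ll1$ from the existence part of the theorem of \cite{MRS}, with an exact blow up law and convergence to an exact profile. The stability we obtain is weaker: it holds in finite codimension, and not on an open set. Our profiles are highly excited and are expected to be unstable, see \cite{DF}. We do not prove that a stable profile exists for each intercritical power. Theorem \ref{thmli} is used only for the last assertion of Theorem \ref{thmblowup}.

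\medskip
{\it 3. The semiclassical limit}: Our profiles do not bifurcate from the ground state. They satisfy $|Q_b(y)|^{p-1}=F(b^2|y|^2)(1+O(b^2))$ uniformly in $y$, where $F$ comes from a self similar solution of the compressible Euler equations with negative pressure. Euler profiles were used to produce blow up for the defocusing equation by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. For the focusing sign, self similar solutions of the hydrodynamic system were constructed in \cite{CGSS} as formal candidates for blow up. The bound $\s<\sqrt N$ enters our proof at one point, to exclude a sonic point of the limiting profile at imaginary radii. We do not know whether it is necessary.

\subsection{Strategy of the proof}

We keep $(N,p)$ fixed and use $b$ as the small parameter.

\step{1}{Reduction to a forced oscillator.}
At the scale $R=b|y|$, \eqref{profile} is a singular perturbation of a first order equation. We solve the latter for all real and all imaginary $R$. After a change of variable $R\mapsto z$, the deviation $\phi$ from this solution satisfies
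\[
b^2\Big(\phi''+\frac{N-1}z\phi'\Big)+\phi=O(b^2).
\]
We need a real solution which is regular at the origin and contains neither of the waves $e^{\pm iz/b}$ at infinity. The obstruction is exponentially small in $b$, as in the selection problems studied by Kruskal and Segur \cite{KS}. We never compute it.

\step{2}{Two boundary value problems.}
Along a complex ray the equation has a unique small solution; this is the complex dilation of Aguilar and Combes \cite{AC}. We use a ray close to the real axis and a ray close to the imaginary axis, and let $\Gamma(\omega)$, $\omega=1/b$, be the difference of the two values of $\phi(0)$. This function is holomorphic and exponentially small for large $\omega$ in the whole closed first quadrant. For real $\omega$ the second value of $\phi(0)$ is real.

\step{3}{Selection of $b$.}
Landau's argument on Laplace transforms of nonnegative functions, see \cite{W}, shows that the imaginary part of such a function $\Gamma$ must have arbitrarily large real zeros. At these zeros the first value of $\phi(0)$ is real too. By reflection the solution is then small along two rays, one on each side of the real axis. A maximum principle shows that it is small between them, and this excludes both waves.

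\medskip
Section \ref{sectwo} contains the reduction and section \ref{secthree} the selection of $b$. In section \ref{secfour} we return to the real axis and prove the two theorems.

\medskip
\noindent{\bf Notations} We write $f\lesssim g$ for $f\leq Cg$, and $f\asymp g$ for $f\lesssim g\lesssim f$. Unless otherwise stated, constants depend only on $N$ and $p$. We set $\jz=(1+|z|^2)^{1/2}$. A prime denotes $d/dz$, and
\[
\Delta_z=\partial_z^2+\frac{N-1}z\partial_z,\qquad \Delta_R=\partial_R^2+\frac{N-1}R\partial_R .
\]
We also use $X=R^2$ and $D=R\partial_R=2X\partial_X$. For either sign of $X$, $D$ is the derivative with respect to $\frac12\log|X|$. Condition \eqref{range} is assumed throughout.

\section{Description of the semiclassical regime}\label{sectwo}

In this section we construct the limiting profile, extend it to a complex domain, and write the equation for the deviation from it.

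\subsection{Construction of the limiting profile}

In the variable $R=b|y|$, the function $P=Q_be^{ib|y|^2/4}$ turns \eqref{profile} into
\[
b^2\Delta_RP+\Big(\frac{R^2}4-1-ib\s\Big)P+P|P|^{p-1}=0 .
\]
We look for $Q_b$ in the form
\begin{equation}\label{ansatz}
Q_b(y)=\exp\Big(v(R)+\frac ib\int_0^R\big(\kappa(\varrho)-\tfrac12\big)\varrho\,d\varrho\Big),
\end{equation}
with $v,\kappa$ real, smooth and even. Dividing the equation by $P$ and taking real and imaginary parts, we find that \eqref{profile} is equivalent to
\begin{align}
b^2\big(\Delta_Rv+(\partial_Rv)^2\big)+e^{(p-1)v}&=1+R^2\big(\kappa^2-\tfrac14\big),\label{hyd1}\\
D\kappa+N\kappa+2\kappa Dv&=\s .\label{hyd2}
\end{align}
For $b=0$ this system makes sense for all real $X=R^2$.

\begin{Lemma}[Limiting profile]\label{lemslow}
There is a real analytic function $\kappa_0$ of $X\in\R$ such that, with
\begin{equation}\label{defF}
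F=1+X\big(\kappa_0^2-\tfrac14\big),\qquad\Sigma=F+2\alpha X\kappa_0^2,
\end{equation}
$F$ is positive and $(v_0,\kappa_0)$, $v_0=\frac\alpha2\log F$, solves \eqref{hyd1}, \eqref{hyd2} with $b=0$. Moreover $\kappa_0(0)=\frac{\s}N$ and
\begin{equation}\label{slowbounds}
\kappa_0\asymp1,\qquad\Sigma\asymp1+|X|,\qquad F\asymp\begin{cases}(1+X)^{-1}&\text{for }X\geq0,\\ 1+|X|&\text{for }X\leq0.\end{cases}
\end{equation}
Finally, $\ell=DF/F$ satisfies $-\ell\asymp\frac X{1+X}$ for $X\geq0$, and
\begin{equation}\label{slowinf}
\ell=-2+O(X^{-1}),\qquad\kappa_0=\tfrac12+O(X^{-1})\qquad\text{as }X\to+\infty .
\end{equation}
\end{Lemma}

\pf{Lemma \ref{lemslow}}
\step{1}{Local solution.}
Let
\[
\Pi(\kappa)=\tfrac14-\s\kappa+(N-1)\kappa^2=\big(\tfrac14-\kappa^2\big)+\kappa(N\kappa-\s).
\]
Since $0<\frac{\s}N<\frac12$, $\Pi$ is positive on $[\frac{\s}N,\frac12]$. With $\Sigma$ given by \eqref{defF}, consider the scalar equation
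\begin{equation}\label{odek}
D\kappa_0=\s-N\kappa_0+\frac{2\alpha X\kappa_0\Pi(\kappa_0)}\Sigma .
\end{equation}
Its integral form
\[
\kappa_0(X)=\frac{\s}N+\int_0^1t^{N-1}\Big[\frac{2\alpha X\kappa_0\Pi(\kappa_0)}\Sigma\Big](t^2X)\,dt
\]
is solved by contraction among holomorphic functions on a small disc. For small real $X$ the solution is real, and $\kappa_0-\frac{\s}N$ has the sign of $X$. We continue it to the maximal real interval on which $\Sigma>0$. By \eqref{defF} and \eqref{odek},
\begin{equation}\label{ell}
DF=-2X\Pi+\frac{4\alpha X^2\kappa_0^2\Pi}\Sigma=\ell F,\qquad\ell=-\frac{2X\Pi(\kappa_0)}\Sigma .
\end{equation}
Hence $F>0$, and \eqref{odek} reads $D\kappa_0=\s-N\kappa_0-\alpha\kappa_0\ell$, which is \eqref{hyd2}. Equation \eqref{hyd1} with $b=0$ is the definition of $F$.

\step{2}{The region $X>0$.}
As long as $\kappa_0\in(\frac{\s}N,\frac12)$, $F$ decreases from $F(0)=1$. So $\kappa_0$ cannot reach $\frac12$, where $F=1$. It cannot reach $\frac{\s}N$ either, because $D\kappa_0>0$ there. Thus $0<F<1$ and $\Sigma\asymp1+X$, and the solution exists for all $X>0$. Now $\frac14-\kappa_0^2=(1-F)/X=O(X^{-1})$, so $\Sigma=\frac\alpha2X+O(1)$ and $\Pi(\kappa_0)=\frac\alpha2+O(X^{-1})$. The claims on $\ell$ follow from \eqref{ell}, and $F\asymp(1+X)^{-1}$ follows by integration.

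\step{3}{The region $X<0$.}
Let $\kappa_\infty=\frac{\s}{N+2\alpha}$. By \eqref{odek}, $D\kappa_0<0$ if $\kappa_0=\frac{\s}N$. If $\kappa_0=\kappa_\infty$, then
\[
\Sigma\,D\kappa_0=2\alpha\kappa_\infty\big(\Sigma+X\Pi(\kappa_\infty)\big)=2\alpha\kappa_\infty>0 .
\]
Hence $\kappa_\infty<\kappa_0<\frac{\s}N<\frac12$ and $F\asymp1+|X|$. It remains to bound from below
\[
\varsigma=\frac\Sigma{|X|}=\frac1{|X|}+\frac14-(1+2\alpha)\kappa_0^2 .
\]
We claim that
\begin{equation}\label{Pipos}
\Pi>0\ \text{ on }\ [\kappa_1,\tfrac12],\qquad\kappa_1=\frac1{2\sqrt{1+2\alpha}} .
\end{equation}
For $N=1$ this holds because $\s<\frac12$. For $N\geq2$ and $\s<1$ we have $\Pi(\kappa)\geq(\kappa-\frac12)^2+(1-\s)\kappa$. If $\s\geq1$, then $1+2\alpha=N+1-2\s\leq N-1$. So $\Pi(\kappa)/\kappa=\frac1{4\kappa}+(N-1)\kappa-\s$ increases on $[\kappa_1,+\infty)$, and
\[
\frac{\Pi(\kappa_1)}{\kappa_1}=\frac{N-\s}{\sqrt{N+1-2\s}}-\s .
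\]
This number is positive by \eqref{range}, because
\[
(N-\s)^2-\s^2(N+1-2\s)=(N-\s^2)(N-2\s).
\]
This proves \eqref{Pipos}. Next, \eqref{odek} gives
\[
D\varsigma=-\frac2{|X|}-2(1+2\alpha)\kappa_0(\s-N\kappa_0)+\frac{4\alpha(1+2\alpha)\kappa_0^2\Pi(\kappa_0)}\varsigma .
\]
Suppose that $\varsigma=\eta$ at some point, with $\eta>0$ small. There $|X|^{-1}\lesssim1$ and $(1+2\alpha)\kappa_0^2\geq\frac14-\eta$. By \eqref{Pipos}, $\Pi(\kappa_0)\gtrsim1$, and so $D\varsigma>0$ if $\eta$ is small enough. Since $\varsigma\to+\infty$ as $X\to0^-$, we conclude that $\varsigma>\eta$ throughout. The solution therefore exists for all $X<0$, with $\Sigma\asymp1+|X|$. \qed

\subsection{Extension to a complex domain}

Define
\begin{equation}\label{defz}
\Omega=\sqrt{(p-1)\Sigma},\qquad z=\int_0^R\Omega,\qquad\beta=\frac F\Sigma,\qquad\zeta=\frac z{R\,\Omega} .
\end{equation}
By Lemma \ref{lemslow}, $R\mapsto z$ is odd, is holomorphic near the real and imaginary axes, and maps each axis diffeomorphically onto itself, with $|z|\asymp|R|(1+|R|)$. From now on $z$ is the independent variable. We have $z\partial_z=\zeta D$ and $\beta(0)=\zeta(0)=1$. The functions $\kappa_0,\beta,\zeta,\Omega$ are positive on both axes, and
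\begin{equation}\label{axes}
\kappa_0\asymp\zeta\asymp1\ \text{ on }\R\cup i\R,\qquad\beta\asymp\jz^{-2}\ \text{ on }\R,\qquad\beta\asymp1\ \text{ on }i\R .
\end{equation}
For $\rho>0$ and $0<\theta<\frac\pi{20}$, consider the star shaped domain
\[
\cU=\{|z|<3\rho\}\cup\{|\arg z|<3\theta\}\cup\{|\arg z-\tfrac\pi2|<3\theta\}.
\]

\begin{Definition}
$\cA_l$ is the set of holomorphic functions $f$ on $\cU$ which are even near $0$, are real on both axes, and satisfy $|f^{(j)}(z)|\leq C_j\jz^{-l-j}$ for all $j\geq0$. For a function $f(z,\phi,q)$, we write $f\in\cA_l$ if it is holomorphic on $\cU\times\C^2$, even in $z$ near $0$, real on both axes for real $(\phi,q)$, and if the bounds hold locally uniformly in $(\phi,q)$.
\end{Definition}

Clearly $\cA_l\cA_{l'}\subset\cA_{l+l'}$ and $z\partial_z\cA_l\subset\cA_l$. Also $f\in\cA_0$ implies $(f-f(0))/z^2\in\cA_2$.

\begin{Lemma}[Complex extension]\label{lemext}
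For $\rho,\theta$ small enough, each function
\[
f\in\{\log\kappa_0,\ \log\beta,\ \log\zeta,\ \log\Omega,\ v_0\}
\]
extends holomorphically to $\cU$ and satisfies $f'/z\in\cA_2$. Moreover $|f(z)-f(z_*)|\leq\frac14$ on $\cU$, where $z_*=i|z|$ in the second sector and $z_*=|z|$ elsewhere.
\end{Lemma}

\pf{Lemma \ref{lemext}}
On the axes $1-\beta=2\alpha X\kappa_0^2/\Sigma$. Hence \eqref{defF}, \eqref{odek}, \eqref{ell} and \eqref{defz} give
\begin{gather*}
\ell=-\frac{(1-\beta)\Pi(\kappa_0)}{\alpha\kappa_0^2},\qquad D\log\kappa_0=\frac{\s}{\kappa_0}-N-\alpha\ell,\qquad Dv_0=\frac{\alpha\ell}2,\\
D\log\Omega=\frac{\beta\ell}2+(1-\beta)(1+D\log\kappa_0),\qquad D\log\beta=\ell-2D\log\Omega,\\
z\partial_z\log\zeta=1-\zeta(1+D\log\Omega).
\end{gather*}
So for each of the five functions, $zf'$ is a polynomial in $(\kappa_0^{-1},\beta,\zeta)$. In particular $Y=(\log\kappa_0,\log\beta,\log\zeta)$ solves an autonomous holomorphic system in the variable $\log z$. By \eqref{axes}, the vector field is bounded on the set of points within distance $1$ of the values taken by $Y$ on the axes. Cauchy's existence theorem extends $Y$ to strips of fixed width around the lines $\Im\log z=0$ and $\Im\log z=\frac\pi2$, in which $\kappa_0^{-1},\beta,\zeta$ stay bounded. Then $\log\Omega$ and $v_0$ extend by integration.

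Near the origin the five functions are holomorphic and even. Thus $zf'$ is holomorphic and bounded on a domain of the form $\cU$, and vanishes at $0$. After decreasing $\rho$ and $\theta$, Cauchy's estimates give $zf'\in\cA_0$, and hence $f'/z\in\cA_2$. A further decrease gives the last claim. \qed

\medskip
We fix $\rho$ and $\theta$. By \eqref{axes} and Lemma \ref{lemext}, $\kappa_0^{\pm1},\zeta,\beta\in\cA_0$ and $\beta^{-1}\in\cA_{-2}$. The function
\begin{equation}\label{mu}
\mu=\frac{\s\zeta\beta}{\kappa_0}\quad\text{satisfies}\quad\mu(0)=N,\qquad\Re\mu\geq\tfrac12|\mu|\ \text{ on }\cU,
\end{equation}
because $|\arg\mu|\leq\frac34$.

\subsection{The equation for the deviation}

We introduce new unknowns $(\phi,q)$ by
\begin{equation}\label{unknowns}
v=v_0+w,\qquad\kappa=\kappa_0e^{-2h},\qquad h=\beta(\phi-q),\qquad w=q+h .
\end{equation}

\begin{Lemma}[Reduced system]\label{lemsys}
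There are functions $M_1,M_2,B_0\in\cA_0$ and $B_1,H\in\cA_2$ of $(z,\phi,q)$, independent of $b$, such that \eqref{hyd1}, \eqref{hyd2} become
\begin{align}
b^2\Delta_z\phi+\phi&=\cF,\qquad\cF=M_1-b^2\big(B_0+B_1z\phi'+\beta(\phi')^2\big),\label{sys1}\\
zq'+\mu q&=\mu(\phi+M_2).\label{sys2}
\end{align}
The functions $M_1,M_2$ vanish to second order at $\phi=q=0$, and $H$ vanishes there. For a solution,
\begin{equation}\label{wprime}
w'=\beta(\phi'+zH).
\end{equation}
\end{Lemma}

\pf{Lemma \ref{lemsys}}
Equation \eqref{hyd2} says that $D\log(\kappa e^{2v})=\s/\kappa-N$. Since $\kappa e^{2v}=\kappa_0e^{2v_0}e^{2q}$, it is equivalent to $2Dq=\frac{\s}{\kappa_0}(e^{2h}-1)$. This is \eqref{sys2} with
\[
M_2=\frac{e^{2h}-1-2h}{2\beta}.
\]
Differentiating $w=\beta\phi+(1-\beta)q$ and using \eqref{sys2}, we get \eqref{wprime} with
\[
H=\frac{\beta'}{z\beta}(\phi-q)+\frac{1-\beta}{z^2}\,\frac{\s\zeta}{\kappa_0}(\phi-q+M_2).
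\]
Next, $\partial_R=\Omega\partial_z$ and
\[
\Delta_R=\Omega^2(\Delta_z+Az\partial_z),\qquad A=\frac{\Omega'}{z\Omega}+(N-1)\frac{\zeta-1}{z^2}\in\cA_2 .
\]
Let $\tilde A=A+2v_0'/z$ and $E=\Delta_zv_0+Azv_0'+(v_0')^2$; both are in $\cA_2$. Subtract from \eqref{hyd1} the definition of $F$ and divide by $\beta\Omega^2=(p-1)F$. The result is
\begin{equation}\label{inter}
\frac{b^2}\beta\big(\Delta_zw+\tilde Azw'+(w')^2+E\big)+\frac{e^{(p-1)w}-1}{p-1}+\frac{1-\beta}{4\beta}(1-e^{-4h})=0 .
\end{equation}
The linear part of the last two terms is $w+(1-\beta)(\phi-q)=\phi$, and we define $M_1$ by writing their sum as $\phi-M_1$. As $h/\beta=\phi-q$, both $M_1$ and $M_2$ are entire functions of $(\beta,\phi,q)$. So they belong to $\cA_0$, and $H\in\cA_2$. By \eqref{wprime}, the coefficient of $b^2$ in \eqref{inter} equals
\begin{multline*}
\Delta_z\phi+NH+z\partial_zH+\partial_\phi H\,z\phi'+\partial_qH\,\mu(\phi-q+M_2)\\
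+\Big(\frac{\beta'}{z\beta}+\tilde A\Big)(z\phi'+z^2H)+\beta(\phi'+zH)^2+\frac E\beta .
\end{multline*}
This has the form $\Delta_z\phi+B_0+B_1z\phi'+\beta(\phi')^2$ with $B_0\in\cA_0$ and $B_1\in\cA_2$. \qed

\section{Selection of the self similar speed}\label{secthree}

In this section $b$ is complex and $\omega=1/b$. We solve \eqref{sys1}, \eqref{sys2} along rays $z=\tau|x|$, $x\in\R^N$, and compare the solutions at the origin.

\subsection{The two linear problems}

For $\Im k>0$, the operator $(1+k^{-2}\Delta)^{-1}$ on $\R^N$ is the convolution with
\[
G_k(x)=-\frac{ik^2}4\Big(\frac k{2\pi|x|}\Big)^{\frac N2-1}H^{(1)}_{\frac N2-1}(k|x|),
\]
where $H^{(1)}$ denotes the Hankel function. This kernel is holomorphic in $k$ and real for $k\in i\R_+$. It satisfies $\int G_k=1$ and $G_{tk}(x)=t^NG_k(tx)$ for $t>0$. Let $\frac\theta4\leq\arg k\leq\pi-\frac\theta4$. For $|k|=1$, the standard bounds on Hankel functions show that $|G_k|+|\nabla G_k|$ is $O(|x|^{1-N})$ for $|x|\leq1$ and $O(e^{-|x|\Im k})$ for $|x|\geq1$. By scaling, there is $\nu>0$ such that, in this whole sector,
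\begin{equation}\label{kernel}
\int_{\R^N}e^{\nu|k||x|}\big(|G_k|+|k|^{-1}|\nabla G_k|\big)dx\lesssim1 .
\end{equation}

Let $g$ be continuous on a segment $[0,z]\subset\cU$. Since $\mu(0)=N>0$, the only bounded solution of $zq'+\mu q=\mu g$ on this segment is $q=\cV g$, where
\[
\cV g(z)=\int_0^1\exp\Big(-\int_t^1\mu(t_1z)\frac{dt_1}{t_1}\Big)\mu(tz)g(tz)\frac{dt}t .
\]
It is continuous up to $z=0$. By \eqref{mu}, the modulus of the kernel is at most $2\frac d{dt}\exp(-\int_t^1\Re\mu(t_1z)\frac{dt_1}{t_1})$. Therefore
\begin{equation}\label{volterra}
|\cV g(z)|\leq2\sup_{[0,z]}|g| .
\end{equation}

\subsection{Solutions along complex rays}

Let $\omega_0$ be a large constant. We call $(\omega,\tau,L)\in\C^2\times\{\rho,\infty\}$ {\it admissible} if, with $k=\omega\tau$,
\[
|\omega|>\omega_0,\qquad\tfrac12<|\tau|<2,\qquad\tfrac\theta4<\arg k<\pi-\tfrac\theta4,\qquad\tau[0,L)\subset\cU .
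\]
The last condition is automatic for $L=\rho$. For $L=\infty$ it means that $\tau$ lies in one of the two sectors of $\cU$.

We identify a radial function on $\{x\in\R^N:|x|<L\}$ with a function of $z=\tau|x|$, so that $b^2\Delta_z=k^{-2}\Delta_x$. For radial $\phi\in\mathcal C^1$ and $q\in\mathcal C^0$ we set
\[
[\phi,q]=|\phi|+|b||\phi'|+|q|=|\phi|+|k|^{-1}|\nabla\phi|+|q| .
\]
Consider on $\{|x|<L\}$ the system
\begin{equation}\label{fixed}
\phi=G_k*({\bf 1}_{|x|<L}\,\cF),\qquad q=\cV(\phi+M_2).
\end{equation}
Its solutions satisfy \eqref{sys1}, \eqref{sys2} along the ray, and $\phi'(0)=0$.

\begin{Prop}[Solutions along rays]\label{propray}
Let $\omega_0$ be large enough. For admissible $(\omega,\tau,L)$, \eqref{fixed} has a unique solution with $[\phi,q]\leq|b|^{3/2}$, and this solution satisfies $[\phi,q]\lesssim|b|^2$. The number $a_L(\omega,\tau)=\phi(0)$ has the following properties.

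\noindent(i) It is holomorphic in $(\omega,\tau)$.

\noindent(ii) $\partial_\tau a_\infty=0$.

\noindent(iii) $a_\infty(\omega,i)$ is real for real $\omega>\omega_0$.

\noindent(iv) If $(\omega,\tau,\infty)$ is admissible, then $|a_\infty(\omega,\tau)-a_\rho(\omega,\tau)|\leq e^{-\nu\rho|\omega|/2}$.
\end{Prop}

\pf{Proposition \ref{propray}}
\step{1}{Existence and uniqueness.}
By Lemma \ref{lemsys}, at any point of $\cU$,
\begin{equation}\label{size}
[\phi,q]\leq|b|^{3/2}\quad\text{implies}\quad|\cF|+|M_2|\lesssim|b|^2 .
\end{equation}
If $\delta$ denotes the difference between two such pairs, we also have the pointwise bound
\begin{equation}\label{lip}
|\delta\cF|+|\delta M_2|\lesssim|b|\,[\delta\phi,\delta q].
\end{equation}
The largest contribution to \eqref{lip} is $b^2B_1z\,\delta\phi'$. Define $(\phi,q)\mapsto(\tilde\phi,\tilde q)$ by
\[
\tilde\phi=G_k*({\bf 1}_{|x|<L}\,\cF),\qquad\tilde q=\cV(\tilde\phi+M_2),
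\]
where $\cF$ and $M_2$ are evaluated at $(\phi,q)$. By \eqref{kernel}, \eqref{volterra}, \eqref{size} and \eqref{lip}, this map sends the ball $\sup[\phi,q]\leq|b|^{3/2}$ into a ball of radius $C|b|^2$, and its Lipschitz constant is $O(|b|)$. Its fixed points are the solutions of \eqref{fixed}.

\step{2}{Dependence on the parameters.}
The iterates starting from $(0,0)$, and the gradients of their first components, are continuous in $(x,\omega,\tau)$ and holomorphic in $(\omega,\tau)$. They converge uniformly, which gives (i).

For real $t$ close to $1$, the pair $(\phi,q)(tx)$ solves the problem $(\omega,t\tau,\infty)$ with the same bound. By uniqueness $a_\infty(\omega,t\tau)=a_\infty(\omega,\tau)$, and (ii) follows from (i).

For $\tau=i$ and real $\omega$, the kernels of $G_k$ and $\cV$ and all the coefficients are real. Moreover $z\phi'=x\cdot\nabla\phi$ and $(\phi')^2=-\nabla\phi\cdot\nabla\phi$. So the iterates are real, which gives (iii).

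\step{3}{Localization.}
Let $\delta$ now denote the difference on $\{|x|<\rho\}$ between the solutions with $L=\infty$ and $L=\rho$, and let
\[
d=\sup_{|x|<\rho}e^{\nu|k|(\rho-|x|)}[\delta\phi,\delta q]<+\infty .
\]
We use \eqref{lip} for $|x|<\rho$ and \eqref{size} for $|x|\geq\rho$. They show that the two functions ${\bf 1}_{|x|<L}\cF$ differ on $\R^N$ by at most
\[
C(|b|d+|b|^2)e^{\nu|k|(|x|-\rho)} .
\]
By \eqref{kernel}, a bound of the same form holds for $|\delta\phi|+|b||\delta\phi'|$. The weight increases with $|x|$, so by \eqref{volterra} and \eqref{lip} it holds for $|\delta q|$ as well. Thus $d\lesssim|b|d+|b|^2$, and $d\leq1$. Evaluating at $x=0$ gives (iv). \qed

\subsection{Comparison of the two sectors}

For $|\omega|>\omega_0$ and $-\frac\theta4<\arg\omega<\frac\pi2+\frac\theta4$, define
\[
a(\omega)=a_\infty(\omega,e^{i\theta}),\qquad\Gamma(\omega)=a(\omega)-a_\infty(\omega,ie^{-i\theta}).
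\]
Both triples are admissible, so $\Gamma$ is holomorphic on this set.

\begin{Prop}[Exponential smallness]\label{propgamma}
There is $c>0$ such that $|\Gamma(\omega)|\lesssim e^{-c|\omega|}$ on this set. Moreover $\Im\Gamma(\omega)=\Im a(\omega)$ for real $\omega>\omega_0$.
\end{Prop}

\pf{Proposition \ref{propgamma}}
Fix $\omega$. The triple $(\omega,\tau,\rho)$ is admissible for every $\tau$ in the connected open set
\[
\mathcal T=\big\{\tfrac12<|\tau|<2,\ \ \tfrac\theta2<\arg\tau<\tfrac\pi2-\tfrac\theta2\big\},
\]
which contains $e^{i\theta}$ and $ie^{-i\theta}$ and does not depend on $\omega$. The function $f(\tau)=a_\rho(\omega,\tau)-a(\omega)$ is holomorphic on $\mathcal T$, and $|f|\leq1$. By (ii) and (iv) of Proposition \ref{propray}, $|f|\leq e^{-\nu\rho|\omega|/2}$ on a fixed disc centered at $e^{i\theta}$. We apply the three circles theorem along a fixed finite chain of discs in $\mathcal T$. It gives $|f(ie^{-i\theta})|\leq e^{-c|\omega|}$ with $c>0$ independent of $\omega$. Another use of (iv), at $\tau=ie^{-i\theta}$, proves the bound on $\Gamma$.

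For real $\omega$, the triples $(\omega,ie^{-it},\infty)$, $0\leq t\leq\theta$, are admissible. By (ii) and (iii), $a_\infty(\omega,ie^{-i\theta})=a_\infty(\omega,i)$ is real. \qed

\subsection{An oscillation argument}

The next proof is Landau's positivity argument, see \cite{W}, combined with P\'olya's device of removing sign changes by an infinite product \cite{Po}.

\begin{Prop}[Selection of $b$]\label{propselect}
There is a strictly increasing sequence of real numbers $\omega_n\to+\infty$ such that $\sum_n\omega_n^{-1}=+\infty$ and $a(\omega_n)\in\R$.
\end{Prop}

\pf{Proposition \ref{propselect}}
Let $\omega_*=\omega_0+1$. The function $\Im\Gamma=\Im a$ is real analytic on $[\omega_*,+\infty)$. If it vanishes identically, there is nothing to prove. Otherwise its zeros are isolated, and we assume by contradiction that the sum of their inverses is finite.

Let $\mathcal P(\omega)=\pm\prod_j(1-\omega/\tilde\omega_j)$, where the $\tilde\omega_j$ are the points of $(\omega_*,+\infty)$ at which $\Im\Gamma$ changes sign. This function is entire and real on $\R$. Since $\sum\tilde\omega_j^{-1}<+\infty$, it satisfies $|\mathcal P(\omega)|\leq C_\eta e^{\eta|\omega|}$ for every $\eta>0$. So $g(t)=(\mathcal P\Gamma)(\omega_*+t)$ is holomorphic near the closed first quadrant, and $|g(t)|\leq Ce^{-c|t|/2}$ in this quadrant. For a suitable choice of the sign, $\Im g\geq0$ on $\R_+$, and $\Im g$ is not identically zero there. For $\xi\in\R$ let
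\[
I(\xi)=\int_0^\infty e^{\xi t}\Im g(t)\,dt\in(0,+\infty],\qquad J(\xi)=\Re\int_0^\infty e^{i\xi t}g(it)\,dt .
\]
Rotating the contour shows that $I=J$ for $\xi\leq0$. The function $J$ is bounded on $\R$, and it extends holomorphically to the strip $|\Im\xi|<\frac c2$.

Suppose that $I=J$ on $(-\infty,\xi_1)$, and let $\xi_0<\xi_1$. Then
\[
J^{(j)}(\xi_0)=\int_0^\infty t^je^{\xi_0t}\Im g(t)\,dt\qquad\forall j\geq0 .
\]
Summing the Taylor series of $J$ by monotone convergence, we get $I=J$ on $[\xi_0,\xi_0+\frac c2)$. By iteration $I=J$ on $\R$, and so $I$ is bounded. But $I(\xi)\to+\infty$ as $\xi\to+\infty$, a contradiction. \qed

\section{Existence of the self similar regime}\label{secfour}

\subsection{Return to the real axis}

Let $\cS=\{|\arg z|\leq\theta\}\cup\{0\}$.

\begin{Prop}[Solution in a sector]\label{propsector}
Let $b>0$ be small enough, and assume that $a(1/b)\in\R$. Then \eqref{sys1}, \eqref{sys2} has a solution which is holomorphic in a neighborhood of $\cS$, even near $0$ and real on $\R_+$. On the ray $\arg z=\theta$ it coincides with the solution of Proposition \ref{propray}, and
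\begin{equation}\label{sectorbound}
[\phi,q]\lesssim b^2\quad\text{on }\cS .
\end{equation}
\end{Prop}

\pf{Proposition \ref{propsector}}
\step{1}{The origin.}
If $f\in\mathcal C^1$ solves $b^2\Delta_zf+f=g$ on a segment $[0,z]$, with $g$ continuous and $f'(0)=0$, then
\begin{equation}\label{origin}
f'(z)=\frac z{b^2}\int_0^1t^{N-1}(g-f)(tz)\,dt .
\end{equation}
By Gronwall's lemma, for every $K>0$,
\begin{equation}\label{gronwall}
|f(z)|+b^2\Big|\frac{f'(z)}z\Big|\leq C_K\Big(|f(0)|+\sup_{[0,z]}|g|\Big)\qquad\text{if }|z|\leq Kb .
\end{equation}

Let $(\phi,q)$ be the solution associated with $(1/b,e^{i\theta},\infty)$, and let $a=a(1/b)=O(b^2)$. It satisfies
\[
\phi=a+\int_0^z\phi',\qquad\phi'=\frac z{b^2}\int_0^1t^{N-1}(\cF-\phi)(tz)\,dt,\qquad q=\cV(\phi+M_2).
\]
We view this as a fixed point problem for $(\phi',q)$ on $|z|\leq r_0$, in the set $|\phi'|\leq1$, $|q|\leq b^{3/2}$. For $r_0\leq b^3$ this set is preserved, and the Lipschitz constant in the uniform norm is $O(r_0b^{-2}+b^{3/2})$. This is true both for holomorphic functions on the disc and for continuous functions on a radius. Hence $(\phi,q)$ extends holomorphically to a small disc.

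The coefficients are even and real, and $a$ is real. By uniqueness the extension is even and commutes with complex conjugation. By reflection, it continues as a solution along the ray $\arg z=-\theta$. Thus
\begin{equation}\label{sides}
[\phi,q]\lesssim b^2\quad\text{on the two rays }\arg z=\pm\theta .
\end{equation}

\step{2}{Bootstrap between the two rays.}
Let $\cS_L=\cS\cap\{\Re z\leq L\}$. Let $L^*$ be the supremum of those $L$ for which the solution extends holomorphically to a neighborhood of $\cS_L$, with $[\phi,q]\leq b^{3/2}$ on $\cS_L$. By step 1, $L^*>0$. Fix $L<L^*$. By \eqref{size}, $|\cF|+|M_2|\lesssim b^2$ on $\cS_L$.

If $\Re z\leq2Nb$, then \eqref{gronwall} gives $|\phi|+b|\phi'|\lesssim b^2$. If $2Nb\leq\xi\leq L$, consider the vertical segment $z=\xi+it$, $|t|\leq\xi\tan\theta$. Along it, by \eqref{sys1}, the functions $\phi_\pm=\phi\mp ib\phi'$ satisfy
\[
\pm b\,\partial_t\phi_\pm+\phi_\pm=\cF-b^2\frac{N-1}z\phi' .
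\]
Let $d$ be the maximum of $|\phi_+|$ and $|\phi_-|$ on the segment. Since $b|\phi'|\leq d$, the right hand side is at most $Cb^2+\frac d2$ in modulus. We integrate the equation for $\phi_+$ upwards from the lower end and the equation for $\phi_-$ downwards from the upper end. Both are damped in these directions. With \eqref{sides} we obtain $d\leq Cb^2+\frac d2$.

Therefore $|\phi|+b|\phi'|\lesssim b^2$ on $\cS_L$. Then $|q|\lesssim b^2$ by \eqref{sys2} and \eqref{volterra}. The constants do not depend on $L$ or $b$, so the bound $b^{3/2}$ has been strictly improved. The system is regular on $\cU\setminus\{0\}$. If $L^*$ were finite, Cauchy's existence theorem would extend the solution, with the bound $b^{3/2}$, beyond $\Re z=L^*$. Hence $L^*=+\infty$, and \eqref{sectorbound} holds. \qed

\subsection{Proof of Theorem \ref{thmprofile}}

Let $b=b_n=1/\omega_n$ be given by Proposition \ref{propselect}, after discarding finitely many terms. Proposition \ref{propsector} and \eqref{unknowns} give a real, analytic and even solution $(v,\kappa)$ of \eqref{hyd1}, \eqref{hyd2} for real $R$. So \eqref{ansatz} defines a smooth radial solution $Q_b$ of \eqref{profile}, which does not vanish. Since $w=O(b^2)$, we have $Q_b(0)=1+O(b^2)$ and $|Q_b|^{p-1}=F\,(1+O(b^2))$.

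\step{1}{Behavior at infinity.}
By \eqref{ansatz}, \eqref{defF} and \eqref{unknowns},
\begin{equation}\label{logder}
D\log Q_b=\frac{\alpha\ell}2+\zeta zw'+\frac ib\Big(\frac{F-1}{\kappa_0+\frac12}+R^2\kappa_0(e^{-2h}-1)\Big).
\end{equation}
We extend $R=z/(\zeta\Omega)$ and $F=e^{(p-1)v_0}$ to $\cS$ by Lemma \ref{lemext}. On $\cS\cap\{|z|\geq1\}$, this lemma and \eqref{slowbounds}, \eqref{axes} give
\[
|R|^2\asymp|z|,\qquad|F|\asymp|z|^{-1},\qquad|\beta|\asymp|z|^{-2},\qquad\Re\kappa_0>0 .
\]
By \eqref{sectorbound} and \eqref{wprime}, $h=O(|z|^{-2})$ and $zw'=O(|z|^{-1})$ there. So the right hand side of \eqref{logder} is holomorphic and bounded on this set. Since $D=\zeta^{-1}z\partial_z$, Cauchy's estimates show that $D^j\log Q_b$ is bounded for large real $z$, for every $j\geq1$. On the real axis, \eqref{slowinf} and \eqref{logder} also give, for fixed $b$,
\[
D\log Q_b=-\alpha-\frac ib+O(R^{-2}).
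\]
As $D=r\partial_r$, these two facts imply \eqref{tail}.

\step{2}{Monotonicity.}
For $z>0$, Lemma \ref{lemslow} and \eqref{wprime} give
\[
-v_0'=-\frac{\alpha\zeta\ell}{2z}\asymp\frac z{\jz^2},\qquad|w'|\lesssim\frac z{\jz^2}\Big(\frac{|\phi'|}z+b^2\Big).
\]
To get $v'<0$ for small $b$, it suffices to show that $\sup_{z>0}|\phi'|/z\to0$ as $b\to0$. Fix $K$ large. For $z\geq Kb$, \eqref{sectorbound} gives $|\phi'|/z\lesssim K^{-1}$.

Let $B=B_0(0,0,0)$. By \eqref{sectorbound}, $\cF=-b^2B+O(b^3+b^2|z|)$ on $\cS$. We insert this in \eqref{fixed} on the ray $\arg z=\theta$. Using $\int G_k=1$ and \eqref{kernel}, we find $\phi(0)=-b^2B+O(b^3)$. Then \eqref{gronwall}, applied to $f=\phi+b^2B$, gives $|\phi'|/z\leq C_Kb$ for $0<z\leq Kb$. We let $b\to0$ and then $K\to+\infty$. Theorem \ref{thmprofile} follows, after discarding finitely many more $b_n$. \qed

\subsection{Proof of Theorem \ref{thmblowup}}

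We integrate backwards from the singularity, as in \cite{M}, \cite{BW}. To handle powers for which $g(u)=u|u|^{p-1}$ is not smooth at $0$, we work with solutions that do not vanish and decay polynomially, as in \cite{CN}.

From now on constants may depend on $b$ and $m$. We may assume that $m$ is even and $m\geq6N$. We translate time so that blow up occurs at $t=0$, and work on $[-T,0)$ with $T\leq1$. By Theorem \ref{thmprofile}, for every multi-index $J$,
\begin{equation}\label{Sbounds}
|S|\asymp\big(\sqrt{|t|}+|x|\big)^{-\alpha},\qquad|\partial^JS|\leq C_J\big(\sqrt{|t|}+|x|\big)^{-\alpha-|J|} .
\end{equation}
Using \eqref{nls}, all space-time derivatives of $S$ are locally bounded in $x\neq0$, uniformly as $t\to0$. So $S$ is smooth up to $t=0$ there, and by \eqref{tail}, $S(0,x)=c^*|x|^{-\alpha-i/b}$ with $c^*\neq0$.

\step{1}{Approximate solution.}
Let $\psi$ be smooth, radial and positive, with $\psi=1$ for $|x|\leq3$ and $\psi=|x|^{-N}$ for $|x|\geq4$. Set $u^*=\psi S(0,\cdot)$. A function $u^*W$ solves \eqref{nls} if and only if
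\[
\mathcal R(W):=i\partial_tW+\Delta W+2\frac{\nabla u^*}{u^*}\cdot\nabla W+\frac{\Delta u^*}{u^*}W+|u^*|^{p-1}g(W)=0 .
\]
We say that $f$ has order $-j$ if $|\partial^Jf|\leq C_J|x|^{-j-|J|}$ on $\{|x|\geq1\}$ for all $J$. Then $\nabla u^*/u^*$ has order $-1$, while $\Delta u^*/u^*$ and $|u^*|^{p-1}$ have order $-2$.

Given an integer $K\geq m$, let $W=1+\sum_{j=1}^Kt^jW_j$, where $W_j$ is chosen inductively to cancel the Taylor coefficient of $t^{j-1}$ in $\mathcal R(W)$. Since $g$ is smooth near $1$, $W_j$ is radial and has order $-2j$. For small $t$, $\partial_t^K\mathcal R(W)$ has order $-2K-2$ uniformly in $t$, and by Taylor's formula so does $t^{-K}\mathcal R(W)$.

On $1\leq|x|\leq2$, the function $S/u^*$ is a smooth solution of $\mathcal R=0$ and equals $1$ at $t=0$. So $W$ is its Taylor polynomial in $t$ of degree $K$. It follows that
\[
U=\chi S+(1-\chi)u^*W,\qquad\mathcal E=i\partial_tU+\Delta U+g(U)
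\]
satisfy
\begin{equation}\label{error}
|\partial^J\mathcal E|\leq C_{J,K}|t|^K\langle x\rangle^{-N-2K} .
\end{equation}
If $T$ is small depending on $K$, then $U/u^*-1$ and its space derivatives up to order $m$ are at most $\frac12$ in modulus for $|x|\geq1$. Write $\tilde\partial=\sqrt{|t|}\,\partial_x$. By \eqref{Sbounds} and $\alpha<N$,
\begin{equation}\label{Ubounds}
|U|\gtrsim\langle x\rangle^{-2N},\qquad|U|^{p-1}\lesssim|t|^{-1},\qquad|\tilde\partial^JU|\lesssim|U|\quad\text{for }|J|\leq m,
\end{equation}
with constants {\it independent of $K$}.

\step{2}{Linear and nonlinear estimates.}
Let
\[
\|f\|_t=\sum_{|I|+|J|\leq m}|x^I\tilde\partial^Jf|_{L^2}.
\]
We have $xe^{i\delta\Delta}=e^{i\delta\Delta}(x-2i\delta\nabla)$, so $e^{i\delta\Delta}$ is uniformly bounded for $\|\cdot\|_t$ when $|\delta|\leq|t|\leq1$. Hence
\begin{equation}\label{linear}
\|e^{i(t-s)\Delta}f\|_t\lesssim(t/s)^{m/2}\|f\|_s\qquad\text{for }-1\leq t\leq s<0 .
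\end{equation}
Since $3N+\frac m2\leq m$, the embedding $H^N\subset L^\infty$ and \eqref{Ubounds} give
\begin{equation}\label{pointwise}
|\tilde\partial^Jf|\lesssim|t|^{-m/2}\|f\|_t\,|U|\qquad\text{for }|J|\leq\tfrac m2 .
\end{equation}
We claim that if $\|f_1\|_t,\|f_2\|_t\leq|t|^m$ and $T$ is small, then
\begin{equation}\label{nonlinear}
\|g(U+f_1)-g(U+f_2)\|_t\lesssim|t|^{-1}\|f_1-f_2\|_t .
\end{equation}
Indeed, let $f$ be a convex combination of $f_1$ and $f_2$. By \eqref{pointwise}, $|\tilde\partial^Jf|\leq\frac12|U|$ for $|J|\leq\frac m2$. In particular the real derivatives of $g$ of order $j+1$ at $U+f$ are $O(|U|^{p-1-j})$. By the mean value formula and the chain rule, $\tilde\partial^J[g(U+f_1)-g(U+f_2)]$ is bounded by averages in $f$ of terms
\[
C|U|^{p-1}\,|\tilde\partial^{J_0}(f_1-f_2)|\prod_{l=1}^j\frac{|\tilde\partial^{J_l}U|+|\tilde\partial^{J_l}f|}{|U|},\qquad J_0+\dots+J_j=J .
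\]
All the quotients are bounded, except for at most one quotient $|\tilde\partial^{J_l}f|/|U|$ with $|J_l|>\frac m2$. In that case $|J_0|<\frac m2$. We then apply \eqref{pointwise} to $f_1-f_2$, and estimate $x^I\tilde\partial^{J_l}f$ in $L^2$ by $|t|^m$. With \eqref{Ubounds}, this proves \eqref{nonlinear}. The constants in \eqref{linear} and \eqref{nonlinear} do not depend on $K$.

\step{3}{Exact solution.}
Consider the continuous radial functions $f$ on $[-T,0)$ with $\sup_t|t|^{-K}\|f(t)\|_t\leq1$, and the map
\[
f\mapsto-i\int_t^0e^{i(t-s)\Delta}\big[g(U+f)-g(U)+\mathcal E\big](s)\,ds .
\]
By \eqref{linear} and \eqref{nonlinear}, its Lipschitz constant is at most $C/(K-\frac m2)$. We fix $K$ so that this is less than $\frac12$. By \eqref{error}, the image of $0$ has norm at most $C_KT$. For small $T$ there is therefore a fixed point. Then $u=U+f$ solves \eqref{nls}, belongs to $\mathcal C([-T,0),H^m)$, and $|f(t)|_{H^m}\lesssim|t|^{K-m/2}$. Consequently
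\[
u-\chi S=(1-\chi)u^*W+f\to(1-\chi)u^*\quad\text{in }H^m\ \text{ as }t\to0 .
\]
Since $H^m\subset L^\infty$ and $|Q_b|$ is maximal at the origin, $\lambda^\alpha|u|_{L^\infty}\to|Q_b(0)|$.

\step{4}{Description of the singularity.}
Split $\chi S$ by a smooth dyadic partition into pieces supported in $|x|\asymp2^{-j}$, $j\geq0$. Each piece converges in $\mathcal C^\infty$ as $t\to0$. By \eqref{Sbounds} and interpolation, its $H^\sigma$ norm is $O(2^{-j(\s-\sigma)})$ uniformly in $t$. Hence $\chi S(t)\to\chi u^*$ in $H^\sigma$ for $0\leq\sigma<\s$, and (i) is proved.

If $\s<1$, then $\alpha+1>\frac N2$, and $(1-\chi)S$ is bounded in $\dot H^1$ by \eqref{Sbounds}. So is $u-S$. By scaling,
\[
|\nabla\e(t)|_{L^2}=\lambda^{1-\s}(t)\,|\nabla(u-S)(t)|_{L^2}\lesssim\lambda^{1-\s}(t).
\]
Finally, Theorem \ref{thmprofile} shows that $Q_b$ satisfies all the assumptions of Theorem \ref{thmli}. This gives (ii). \qed

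\end{document}
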